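\documentclass[12pt, a4paper, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

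\begin{document}

\title[Asymptotic moments for sums of two prime squares]{Asymptotics for the moments of the number of representations as sums of two prime squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula, for every real $k$, for the $k$th moment of the number of representations of an integer as a sum of two prime squares. For $k\ge4$ the moment is $C_kx(\log x)^{2^{k-1}-2k-1}$ with an explicit constant $C_k$ and relative error $(\log\log x)^{O_k(1)}/\log x$. In this range only the order of magnitude was known, for integer $k$, by work of Sabuncu and Gou. We also obtain asymptotic formulae for all factorial moments and for the number of integers with exactly two essentially different representations, and we count the integers with at least $r\ge3$ such representations up to a power of $\log\log x$.
\end{abstract}

\maketitle

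\section{Introduction}
Let $\mathcal P$ be the set of primes, and put
\[
r_2(n)=\#\{(p,q)\in\mathcal P^2:n=p^2+q^2\}.
\]
Without the primality condition the representation function is essentially multiplicative, and its moments can be read off from a Dirichlet series. For a positive integer $k$, the $k$th moment of $r_2$ counts the prime solutions of
\begin{equation}\label{eq:system}
p_1^2+q_1^2=\cdots=p_k^2+q_k^2\le x,
\end{equation}
and asymptotic formulae have been available only when the diagonal solutions dominate.

This is the case for $k=1,2,3$, where
\[
\sum_{n\le x}r_2(n)^k\sim 2^{k-1}\pi\frac{x}{(\log x)^2}.
\]
For $k=1$ this follows from the prime number theorem. The case $k=2$ is due to Erd\H{o}s \cite{Erdos}, with a sharper error term by Rieger \cite{Rieger}, and the case $k=3$ is due to Blomer and Br\"udern \cite{BB}.

For $k\ge4$ the off-diagonal solutions take over. Write
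\[
E(k)=2^{k-1}-2k-1 .
\]
Sabuncu \cite{Sabuncu} bounded the $k$th moment by $O_k(x(\log x)^{E(k)})$ for integers $k\ge5$, lost a factor $\log\log\log x$ at $k=4$, and obtained lower bounds under a conjecture on prime values of linear forms. Gou \cite{Gou} removed both the loss and the conjecture, and so proved
\begin{equation}\label{eq:Gou}
\sum_{n\le x}r_2(n)^k\asymp_k x(\log x)^{E(k)}\qquad(k=4,5,6,\dots).
\end{equation}
He also reduced the error term in the third moment to $O(x/(\log x)^3)$.

Our main result replaces \eqref{eq:Gou} by an asymptotic formula, valid for real $k$. Let $\chi$ be the non-principal character modulo $4$. For real $k\ge1$, put $\alpha=2^{k-1}$ and
\begin{multline}\label{eq:ck}
c_k=\frac{2^{3k-1}}{\Gamma(\alpha)}\Bigl(\frac\pi8\Bigr)^{\alpha}
\prod_{\ell>2}\Bigl(1-\frac1\ell\Bigr)^{\alpha-2k}\Bigl(1-\frac{\chi(\ell)}\ell\Bigr)^{\alpha}\\
\times\left\{\frac12+\frac12\Bigl(1-\frac4{\ell-\chi(\ell)}\Bigr)^k+\frac{\alpha(1+\chi(\ell))}{\ell-1}\right\}.
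\end{multline}
The product runs over the odd primes and converges absolutely to a positive limit. For example,
\[
c_1=\frac\pi2,\qquad c_2=\frac{\pi^2}2\prod_{\ell>2}\Bigl(1+\frac{6+2\chi(\ell)}{(\ell-1)^2}\Bigr).
\]

\begin{thm}\label{thm:main}
For every real $k\ge4$, we have
\[
\sum_{n\le x}r_2(n)^k=2^kc_k\,x(\log x)^{2^{k-1}-2k-1}\left\{1+O_k\Bigl(\frac{(\log\log x)^{O_k(1)}}{\log x}\Bigr)\right\}.
\]
\end{thm}

This is a special case of a formula which holds for every real exponent. Let
\[
\delta=1-\frac{1+\log\log2}{\log2}=0.0860\ldots,\qquad k_*=2-\frac{\log\log2}{\log2}=2.5287\ldots.
\]
Thus $\delta$ is the multiplication table constant. The convex function $E$ takes its minimum at $k_*$, and $E(k_*)=-3-2\delta$. Put
\[
E^*(k)=\max\{E(\kappa)-1,\,E(\kappa-1)\},\qquad\text{where }\kappa=\max\{k,k_*+1\}.
\]
Then $E^*(k)=-3-2\delta$ for $k\le k_*+1$, and $E^*(k)=E(k)-1$ for $k\ge\log12/\log2=3.58\ldots$. For every $k>k_*$ we have $E^*(k)<E(k)$.

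\begin{thm}\label{thm:all}
Let $k$ be any real number, and put $b_k=\pi(1+\log4)+(2^{k-1}-1)c_2$. Then
\begin{multline*}
2^{-k}\sum_{\substack{n\le x\\ r_2(n)>0}}r_2(n)^k=\frac\pi2\frac{x}{(\log x)^2}+b_k\frac{x}{(\log x)^3}+\mathbf 1_{k>k_*}\,c_k\,x(\log x)^{E(k)}\\
+O_k\bigl(x(\log x)^{E^*(k)}(\log\log x)^{O_k(1)}\bigr).
\end{multline*}
\end{thm}

So the leading term changes at $k=3.6598\ldots$, the larger root of $2^{k-1}=2k-1$. The formula also gives the second term in the second and third moments. To state its consequence for the off-diagonal solutions of \eqref{eq:system}, we follow \cite{Gou} and write
\[
R_2(n)=\#\{(p,q)\in\mathcal P^2:2<p<q,\ p^2+q^2=n\},\qquad \mathcal S_k(x)=\sum_{n\le x}(R_2(n))_k,
\]
where $(R)_k=R(R-1)\cdots(R-k+1)$ and $(R)_0=1$.

\begin{cor}\label{cor:factorial}
For every integer $k\ge1$, we have $\mathcal S_k(x)\sim c_kx(\log x)^{E(k)}$. Moreover
\[
\sum_{n\le x}r_2(n)^3=4\pi\frac{x}{(\log x)^2}+8(b_3+c_3)\frac{x}{(\log x)^3}+O\Bigl(\frac{x(\log\log x)^{O(1)}}{(\log x)^{3+2\delta}}\Bigr).
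\]
\end{cor}

As a further application, we consider $\mathcal N_r(x)=\#\{n\le x:R_2(n)=r\}$.

\begin{thm}\label{thm:mass}
We have
\[
\mathcal N_2(x)=\frac{c_2}2\frac{x}{(\log x)^3}+O\Bigl(\frac{x(\log\log x)^{O(1)}}{(\log x)^{3+2\delta}}\Bigr).
\]
For each fixed $r\ge3$ and all large $x$, we have
\[
\#\{n\le x:R_2(n)\ge r\}=\frac{x(\log\log x)^{O(1)}}{(\log x)^{3+2\delta}},
\]
as both an upper and a lower bound.
\end{thm}

Sabuncu \cite[Conjecture 1.7]{Sabuncu} predicted the shape of the first formula and the exponent in the second. His constant for $\mathcal N_2$ differs from ours, since the heuristic there does not include the local factors \eqref{eq:sigma} below. He also conjectured an asymptotic formula for each $\mathcal N_r(x)$ with $r\ge3$, which we do not prove. The constant $\delta$ appears in the same way for sums of a square and a prime square, in work of Granville, Sabuncu and Sedunova \cite{GSS}.

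Let us indicate the main ideas. We never count solutions of \eqref{eq:system} with $k\ge3$ directly. Gou's lower bound compares $r_2$ with the unrestricted representation function through H\"older's inequality. We make this comparison exact: on the integers which dominate the $k$th moment, $R_2(n)$ is almost always close to an explicit expected value $\lambda(n)$. This is a statement about a weighted variance, so it involves only \emph{two} representations of $n$, whatever the value of $k$.

Two representations arise from Gaussian integers $uv$ and $u\bar v$. We are thus led to a bilinear sum in $u$ and $v$ with four prime conditions, and we control it by Gowers norms. This follows the strategy of Green and Sawhney \cite{GS}, who treated the corresponding sum for the single product $uv$; see Achenjang and Woo \cite{AW} for an extension of their work to several linear forms. As in those papers, the tools are the concatenation method of Kuca \cite{Kuca} and Kravitz, Kuca and Leng \cite{KKL}, and Leng's bound \cite{Leng} for the Gowers norms of the primes. Our upper bounds come from sieving in the largest prime factor, as in \cite{Sabuncu}. Because Siegel's theorem is used, the implied constants are ineffective.

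The paper is arranged as follows. Section~\ref{sec:strategy} states two mean value estimates and derives the variance bound from them. Section~\ref{sec:lemmas} contains two lemmas on Gaussian primes and the proof of the first estimate. The bilinear sum is treated in Section~\ref{sec:gowers}, and the second estimate is proved in Section~\ref{sec:pairs}. Theorems~\ref{thm:main} and~\ref{thm:all} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:mass} in Section~\ref{sec:mass}.

\section{Proof Strategy and First Reductions}\label{sec:strategy}
Throughout, $x$ is large, the letters $\ell$ and $p$ denote primes, and
\[
\LL=\log x,\qquad L=\log\log x,\qquad y=\exp(\sqrt{\LL}).
\]
Implied constants may depend on the fixed parameters. We write $A\lessapprox B$ for $A\ll L^{O(1)}B$, and we call a quantity \emph{negligible} if it is $O_A(x\LL^{-A})$ for every $A$. As usual, $P^+(n)$ is the largest prime factor of $n$, with $P^+(1)=1$, and $[M]=\{1,\dots,M\}$.

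By the Cauchy--Schwarz inequality, for fixed $B$ and any set $\mathcal E$ of integers in $[1,2x]$,
\begin{equation}\label{eq:CS}
\sum_{n\in\mathcal E}(\tau(n)\LL)^B\ll (x\,\#\mathcal E)^{1/2}\LL^{O_B(1)}.
\end{equation}
Hence a set of $n$ of negligible size may be discarded from any sum whose terms are $\ll(\tau(n)\LL)^{O(1)}$.

From now on we write $R(n)$, or just $R$, for $R_2(n)$. We have $r_2(n)=2R(n)$ for all but $O(\sqrt x)$ integers $n\le x$, so that
\begin{equation}\label{eq:rR}
2^{-k}\sum_{\substack{n\le x\\r_2(n)>0}}r_2(n)^k=\sum_{\substack{n\le x\\R(n)>0}}R(n)^k+O(x^{2/3}).
\end{equation}
Let $\mathcal M$ be the set of positive integers all of whose prime factors are $1$ modulo $4$, and let $\A=\{2m\le x:m\in\mathcal M\}$. If $n\le x$ and $R(n)>0$, then $n\in\A$. Let $\A^*$ be the set of $n\in\A$ such that
\[
n>xe^{-L^2},\qquad P^+(n)>x^{1/L^2},\qquad p^2\nmid n\ \text{ for all }p>y.
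\]
The number of $x^{1/u}$-friable integers up to $x$ is $O(xe^{-u/2})$ by \cite[Chapter III.5]{Tenenbaum}, so $\A\setminus\A^*$ has negligible size. For fixed $t>0$ and $Y\ge2$ we shall use the standard bounds
\begin{equation}\label{eq:mertens}
\sum_{\substack{m\in\mathcal M\\P^+(m)\le Y}}\frac{t^{\omega(m)}}m\ll(\log Y)^{t/2},\qquad
\sum_{\substack{m\in\mathcal M\\ m\le Y}}t^{\omega(m)}\ll Y(\log Y)^{t/2-1}.
\end{equation}

\subsection{The Expected Number of Representations}
If $\ell\nmid 2n$, the circle $r^2+s^2\equiv n\pmod\ell$ has $\ell-\chi(\ell)$ points. Four of them have $rs\equiv0$ if $n$ is a square modulo $\ell$, and none otherwise. If $\ell\mid n$, then $\ell\nmid rs$ for every coprime solution of $r^2+s^2=n$. We therefore put
\begin{equation}\label{eq:sigma}
\sigma_\ell(n)=\Bigl(1-\frac1\ell\Bigr)^{-2}\times
\begin{cases}1-\dfrac4{\ell-\chi(\ell)}&\text{if $\ell>2$ and $\bigl(\frac n\ell\bigr)=1$},\\[1ex]
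1&\text{otherwise},\end{cases}
\end{equation}
and for $n\in\A$ we define
\[
\Sg(n)=\prod_{\ell\le\LL^2}\sigma_\ell(n),\qquad \eta(n)=\frac{2^{\omega(n)}}{\LL^2},\qquad\lambda(n)=\Sg(n)\eta(n).
\]
Since $n>2$ has $2^{\omega(n)-2}$ coprime representations with $0<r<s$, the quantity $\lambda(n)$ is the natural prediction for $R(n)$. Only $\sigma_3$ and $\sigma_5$ can vanish. By Mertens' theorem,
\begin{equation}\label{eq:Sbounds}
\Sg(n)\ll L^2,\qquad\text{and}\qquad \Sg(n)\gg L^{-2}\ \text{ if }\Sg(n)\ne0 .
\end{equation}

\subsection{The Weighted Variance}
All our theorems follow from the next two propositions. The first is an upper bound for weighted factorial moments of any order.

\begin{prop}\label{prop:upper}
Fix a real number $\kappa$. There is $C=C(\kappa)\ge1$ such that, for all integers $0\le j\le L$,
\[
\sum_{n\in\A^*}\eta(n)^{\kappa-j}(R(n))_j\le L^{C(j+1)}x\LL^{E(\kappa)}.
\]
In particular, for fixed $j$ the same sum over $\A$ is $\lessapprox x\LL^{E(\kappa)}$.
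\end{prop}

The second evaluates the factorial moments of order at most two.

\begin{prop}\label{prop:pairs}
Fix real numbers $\kappa,b\ge2$. There is a constant $c(\kappa,b)$, with $c(k,k)=c_k$, such that for each $j\in\{0,1,2\}$,
\[
\sum_{n\in\A}\eta(n)^{\kappa-j}\Sg(n)^{b-j}(R(n))_j-c(\kappa,b)\,x\LL^{E(\kappa)}\lessapprox x\LL^{E(\kappa)-\min(1,\,2^{\kappa-3})}.
\]
\end{prop}

Here and below $0^0=1$. The important feature is that the main term does not depend on $j$.

\begin{cor}\label{cor:variance}
For fixed $\kappa\ge3$, we have
\[
\sum_{n\in\A}\eta(n)^{\kappa-2}\bigl(R(n)-\lambda(n)\bigr)^2\lessapprox x\LL^{\max\{E(\kappa)-1,\,E(\kappa-1)\}}.
\]
\end{cor}

\begin{proof}[Proof, assuming Propositions~\ref{prop:upper} and~\ref{prop:pairs}]
Write $(R-\lambda)^2=\{(R)_2-2\lambda R+\lambda^2\}+R$. Apply Proposition~\ref{prop:pairs} with $b=2$ to the three terms in braces. Their main terms cancel. For the last term use Proposition~\ref{prop:upper} with $j=1$ and with $\kappa-1$ in place of $\kappa$.
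\end{proof}

The sum $\sum\lambda(n)^k$ is concentrated on integers with about $2^{k-1}L$ prime factors. For these $\eta(n)$ is about $\LL^{2^{k-1}\log2-2}$, which is large precisely when $k>k_*$. In that range Corollary~\ref{cor:variance} will let us expand $R^k$ about $\lambda^k$. Proposition~\ref{prop:upper} will handle the integers with small $\eta(n)$ or unusually large $R(n)$.

\section{Some Lemmas on Gaussian Primes}\label{sec:lemmas}
A Gaussian integer, or the ideal it generates, is \emph{primitive} if its real and imaginary parts are coprime. Let $P(z)=1$ if $|\Re z|$ and $|\Im z|$ are both prime, and $P(z)=0$ otherwise. This function is invariant under conjugation and under multiplication by units. The letters $\varpi,\varpi'$ always denote Gaussian integers whose norm is a rational prime.

The first lemma is a cruder form of \cite[Lemma 4.2]{Sabuncu}, made uniform in the number of linear forms.

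\begin{lem}\label{lem:sieve}
Let $0\le j\le L$ and $x^{1/L^2}\le X\le x$. Let $\beta_1,\dots,\beta_j$ be primitive, pairwise non-associate Gaussian integers with the same norm, which is at most $x$. Then, with an absolute constant $C$,
\[
\#\{\varpi:|\varpi|^2\le X,\ P(\beta_1\varpi)=\cdots=P(\beta_j\varpi)=1\}\le L^{C(j+1)}X\LL^{-2j-1}.
\]
\end{lem}

\begin{proof}
Write $\varpi=r+\ii s$. The $2j$ linear forms $\Re(\beta_i\varpi)$ and $\Im(\beta_i\varpi)$ in $(r,s)$ are pairwise non-proportional, since proportionality would make some $\beta_i/\beta_{i'}$ with $i\ne i'$ a unit. Let $\Delta$ be the product of $2$, the norms $|\beta_i|^2$, and the determinants of all pairs of these forms. Then $0<|\Delta|\le x^{O(L^2)}$, and so $\sum_{\ell\mid\Delta}1/\ell\ll\log L$.

If $\ell\nmid\Delta$, the points of $\mathbb F_\ell^2$ at which $r^2+s^2$ or one of the linear forms vanishes consist of the origin and $2j+1+\chi(\ell)$ distinct lines through it. Their density $g(\ell)$ satisfies
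\[
(2j+1+\chi(\ell))(\ell^{-1}-\ell^{-2})\le g(\ell)\le(2j+3)/\ell .
\]
We sift by the primes $\ell\le z:=x^{1/L^6}$ which do not divide $\Delta$. Over these primes,
\[
(2j+1)L-O((j+1)\log L)\le\sum g(\ell)\ll L^2 .
\]
Use Brun's pure sieve, truncated at $J=2\lceil L^3\rceil$ prime factors. The moduli $d$ are at most $z^J=X^{o(1)}$, and each class modulo $d$ contains $\pi X/d^2+O(\sqrt X)$ points of the disc. So the number of unsifted points is at most
\[
\pi X\left\{\prod(1-g(\ell))+\frac{(\sum g(\ell))^{J+1}}{(J+1)!}\right\}+O(X^{2/3})\le L^{O(j+1)}X\LL^{-2j-1}.
\]
At a point counted in the lemma but removed by the sieve, $r^2+s^2$ or one of the linear forms is at most $z$ in absolute value. There are only $O((j+1)z\sqrt X)$ such points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Write $n\in\A^*$ as $n_0p$ with $p=P^+(n)$, so that $p\nmid n_0$, and choose $\varpi$ of norm $p$. A representation $n=p_1^2+q_1^2$ counted by $R(n)$ gives $p_1\pm \ii q_1=\beta\varpi$ for one choice of sign, with $\beta$ primitive of norm $n_0$. Different representations give non-associate $\beta$, and there are at most $2^{\omega(n_0)}$ choices of $\beta$ up to units. By Lemma~\ref{lem:sieve} with $X=x/n_0$, the sum in the proposition is at most
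\[
L^{O(j+1)}\sum_{n_0\in\A}\Bigl(\frac{2^{\omega(n_0)+1}}{\LL^2}\Bigr)^{\kappa-j}2^{j\omega(n_0)}\frac{x}{n_0\LL^{2j+1}}
\le L^{O(j+1)}\frac{x}{\LL^{2\kappa+1}}\sum_{n_0\in\A}\frac{2^{\kappa\omega(n_0)}}{n_0}.
\]
Now apply \eqref{eq:mertens}. The last assertion of the proposition follows from \eqref{eq:CS}.
\end{proof}

For the second lemma we recall the theorems of Landau--Page and Siegel--Walfisz for $\mathbb Q(\ii)$; see \cite{Fogels,Goldstein,Mitsui}. Let $X\ge3$ and $X'\le X$, and let $\psi$ be a non-principal character of $(\Z[\ii]/d)^\times$, where $d$ is a positive integer. Then for every $A$,
\begin{equation}\label{eq:SW}
\sum_{|\varpi|^2\le X'}\psi(\varpi)\ll_A d^{1/2}X(\log X)^{-A}.
\end{equation}
If $d\le\exp(\sqrt{\log X})$, then with an absolute $c>0$,
\begin{equation}\label{eq:LP}
\sum_{|\varpi|^2\le X'}\psi(\varpi)\ll X\exp(-c\sqrt{\log X}),
\end{equation}
unless $\psi$ is induced by one possible exceptional primitive character $\psi^*$, which depends only on $X$. (If $\psi(\ii)\ne1$ the sum vanishes. Otherwise $\psi$ is a ray class character.)

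\begin{lem}\label{lem:equi}
Fix $C_0\ge1$, and let $Q\le\exp(\LL^{1/10})$. For each $\ell\le Q$, let $\phi_\ell$ be a function on $(\Z[\ii]/\ell)^\times$ with $0\le\phi_\ell\le1+C_0/\ell$ and with mean $\E\phi_\ell\ge1-C_0/\ell$. Then for $y\le X\le x$, any interval $I\subset(y,X]$ and any $A$,
\[
\sum_{|\varpi|^2\in I}\Bigl(\prod_{\ell\le Q}\phi_\ell(\varpi)-\prod_{\ell\le Q}\E\phi_\ell\Bigr)\ll_{A,C_0}X\LL^{-A}.
\]
\end{lem}

\begin{proof}
Write $\phi_\ell=(1+C_0/\ell)(1-g_\ell)$, so that $0\le g_\ell\le1$ and $\E g_\ell\le2C_0/\ell$. As $\prod_{\ell\le Q}(1+C_0/\ell)\ll\LL^{C_0}$, it suffices to treat the functions $1-g_\ell$. Below, $d$ runs over the squarefree integers with $P^+(d)\le Q$, and $g_d=\prod_{\ell\mid d}g_\ell$.

Put $J=\lfloor L^2\rfloor$. By Bonferroni's inequalities, $\prod(1-g_\ell)$ lies between the truncations of $\sum_d\mu(d)g_d$ to $\omega(d)\le J$ and to $\omega(d)\le J+1$. The same holds with $g_\ell$ replaced by its mean. Also
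\[
\sum_{\omega(d)=J+1}\E g_d\le\frac{(2C_0L)^{J+1}}{(J+1)!}\ll_A\LL^{-A}.
\]
Since $Q^{J+1}\le D:=\exp(\LL^{1/9})$, it remains to show that
\[
\sum_{d\le D}\Bigl|\sum_{|\varpi|^2\in I}\bigl(g_d(\varpi)-\E g_d\bigr)\Bigr|\ll X\LL^{-A}.
\]
Expand $g_d-\E g_d$ in the non-principal characters modulo $d$. Each coefficient is at most $\E g_d\le(2C_0)^{\omega(d)}/d$ in absolute value. Since $\log X\ge\LL^{1/2}$, the characters satisfying \eqref{eq:LP} contribute $O(D^3X\exp(-c\LL^{1/4}))$, which is acceptable.

Let $d^*$ be the least positive integer divisible by the conductor of $\psi^*$. A character induced by $\psi^*$ occurs at most once for each $d$, and only if $d^*\mid d$. The corresponding coefficients have total size $\ll(d^*)^{-1/2}\LL^{2C_0}$. Now apply \eqref{eq:SW} to $\psi^*$, with modulus $d^*$.
\end{proof}

\section{Gowers Norms and a Bilinear Estimate}\label{sec:gowers}
In this section $N$ is a large integer and $G=\Z/q\Z$ with $q=10N$. We regard a function supported on $[-N,N]\cap\Z$ as a function on $G$. Its $U^s(G)$ norm is then comparable to the usual $U^s$ norm on the interval. Extend $\Lambda$ to an even function on $\Z$ with $\Lambda(0)=0$, and put
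\begin{equation}\label{eq:cramer}
Q=\exp\bigl((\log N)^{1/10}\bigr),\qquad\Lambda_Q(n)=\prod_{\ell\le Q}\Bigl(1-\frac1\ell\Bigr)^{-1}\mathbf 1_{\ell\nmid n}.
\end{equation}

\begin{thm}[Leng]\label{thm:Leng}
For all $s\ge2$ and $A>0$, we have
\[
\|(\Lambda-\Lambda_Q)\mathbf 1_{[-N,N]}\|_{U^s(G)}\ll_{s,A}(\log N)^{-A}.
\]
\end{thm}

\begin{proof}
On $[1,N]$ this is \cite[Theorem 6]{Leng}, which rests on the inverse theorem of \cite{LSS}, with the Siegel correction removed by \cite[Theorem 2.5]{TT} and Siegel's theorem. The same form is used in \cite{GS}. The statement on $[-N,N]$ follows from the triangle inequality.
\end{proof}

Our aim is the following estimate.

\begin{prop}\label{prop:bilinear}
There are absolute constants $s,C$ with the following property. Let $0<\eps\le1/\log N$, and let $N=UV$ with $V\ge\eps^{-C}$ and $U/V\ge\eps^{-C}$. Let $f_1,\dots,f_4:\Z\to[-1,1]$ be supported on $[-N,N]$, and let $|a_u|,|a'_v|\le1$. If
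\[
\Bigl|\sum_{|u|\le U}\ \sum_{\substack{|v|\le V\\v\ \mathrm{primitive}}}a_ua'_v\,f_1(\Re uv)f_2(\Im uv)f_3(\Re u\bar v)f_4(\Im u\bar v)\Bigr|\ge\eps N^2,
\]
where $u,v\in\Z[\ii]$, then $\|f_i\|_{U^s(G)}\ge\eps^C$ for each $i$.
\end{prop}

\subsection{Box Norms}
A \emph{direction} is the law $\nu$ of the difference of two independent, identically distributed elements of $G$. Its Fourier transform $\widehat\nu(\xi)=\sum_h\nu(h)e^{2\pi\ii\xi h/q}$ lies in $[0,1]$, and a convolution of directions is a direction. For $f:G\to[-1,1]$, put $\Delta_hf(w)=f(w)f(w+h)$ and
\[
[f]_{\nu_1,\dots,\nu_s}=\E_{w\in G}\,\E_{h_1\sim\nu_1,\dots,h_s\sim\nu_s}\Delta_{h_1}\cdots\Delta_{h_s}f(w).
\]
For $s\ge1$ this lies in $[0,1]$. It equals $\|f\|_{U^s(G)}^{2^s}$ when all the $\nu_i$ are uniform. Let $F_M$ be the law of the difference of two independent uniform elements of $[M]$. For integers $d_i$, we write $[f]_{d_1,\dots,d_s;M}$ when $\nu_i$ is the law of $d_ih$ with $h\sim F_M$.

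We use two standard forms of the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT}. First, for functions $f_{\be}:G\to[-1,1]$,
\begin{equation}\label{eq:GCS}
\Bigl|\E_w\E_{h_i\sim\nu_i}\prod_{\be\in\{0,1\}^s}f_{\be}(w+\be\cdot h)\Bigr|^{2^s}\le[f_{\mathbf 0}]_{\nu_1,\dots,\nu_s}.
\end{equation}
Second, if $|g_i|\le1$ and $g_i(l)$ does not depend on the coordinate $l_i$, then
\begin{equation}\label{eq:box}
\Bigl|\E_{l\in[M]^s}f\Bigl(w+\sum_id_il_i\Bigr)\prod_{i=1}^sg_i(l)\Bigr|^{2^s}\le
W(w):=\E_{l^{0},l^{1}\in[M]^s}\prod_{\be\in\{0,1\}^s}f\Bigl(w+\sum_id_il_i^{\be_i}\Bigr).
\end{equation}
This holds on $\Z$ as well as on $G$. Note that $W\ge0$, and that on $G$ we have $\E_wW(w)=[f]_{d_1,\dots,d_s;M}$.

The next lemma is a version of the concatenation argument of \cite{Kuca,KKL}; compare \cite[Section 5]{GS}. We include a proof of the form that we need.

\begin{lem}\label{lem:concat}
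For each $s\ge2$ there are $S\ge2$ and $C$, depending only on $s$, such that the following holds. If $f:G\to[-1,1]$, and the directions $\nu_{1,\theta},\dots,\nu_{s,\theta}$ depend on a random variable $\theta$, then
\[
\bigl(\E_\theta[f]_{\nu_{1,\theta},\dots,\nu_{s,\theta}}\bigr)^C\le\|f\|_{U^S(G)}\max_i\sum_{\xi\in G}\bigl(\E_\theta\widehat{\nu_{i,\theta}}(\xi)\bigr)^4 .
\]
\end{lem}

\begin{proof}
Let $\bnu_\theta$ be a list of $r\ge0$ directions, let $\rho_\theta$ be one more direction, and let $\theta'$ be an independent copy of $\theta$. We claim that
\begin{equation}\label{eq:step}
\bigl(\E_\theta[f]_{\bnu_\theta,\rho_\theta}\bigr)^{2^{2r+1}}\le\E_{\theta,\theta'}[f]_{\bnu_\theta,\bnu_{\theta'},\rho_\theta*\rho_{\theta'}}.
\end{equation}
Indeed, $[f]_{\bnu_\theta,\rho_\theta}=\E_wf(w)D_\theta(w)$, where
\[
D_\theta(w)=\E_{t\sim\rho_\theta}f(w+t)\,\E_{h\sim\bnu_\theta}\prod_{\be\ne\mathbf 0}\Delta_tf(w+\be\cdot h).
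\]
By Cauchy--Schwarz, $(\E_\theta[f]_{\bnu_\theta,\rho_\theta})^2\le\E_{\theta,\theta'}\E_wD_\theta(w)D_{\theta'}(w)$. Fix $\theta,\theta'$ and the two variables $t,t'$. The remaining average has the form \eqref{eq:GCS} for the $2r$ directions $\bnu_\theta,\bnu_{\theta'}$, with $f_{\mathbf 0}(w)=f(w+t)f(w+t')$. So it is at most $[\Delta_{t-t'}f]_{\bnu_\theta,\bnu_{\theta'}}^{1/4^r}$, and \eqref{eq:step} follows from H\"older's inequality. (For $r=0$ no further inequality is needed.)

We may add to both sides of \eqref{eq:step} any list of directions which do not depend on $\theta$. To see this, apply \eqref{eq:step} to the corresponding derivatives of $f$ and use Jensen's inequality.

Now consider an average over independent copies $\theta_1,\theta_2,\dots$ of $\theta$ in which every direction is either \emph{single}, of the form $\nu_{i,\theta_a}$, or \emph{double}, of the form $\nu_{i,\theta_a}*\nu_{i,\theta_{a'}}$ with $a\ne a'$. Let $j_a$ be the number of single directions involving $\theta_a$. If some $j_a\ge1$, fix the other variables and apply \eqref{eq:step} in $\theta_a$, taking $\rho$ to be one of these single directions. After Jensen's inequality we obtain an average of the same kind. In it $\theta_a$ has been replaced by two variables, each with $j_a-1$ single directions, so $\sum_a(2^{j_a}-1)$ has decreased by one. Starting from the average in the lemma, after $2^s-1$ steps all directions are double.

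Run this procedure once more, with the whole tuple $(\theta_1,\theta_2,\dots)$ as the random variable. We obtain
\[
\bigl(\E_\theta[f]_{\nu_{1,\theta},\dots,\nu_{s,\theta}}\bigr)^C\le\E\,[f]_{\rho_1,\dots,\rho_S},
\]
where $S\ge2$ and each $\rho_m$ is a convolution of four independent copies of some $\nu_{i,\theta}$. Put $K_m=\sum_\xi\widehat{\rho_m}(\xi)$. Then $\E K_m=\sum_\xi(\E_\theta\widehat{\nu_{i,\theta}}(\xi))^4$, and $\rho_m\le K_m/q$ pointwise.

We have $[f]_{\bnu,\rho}=\E_{h\sim\rho}[\Delta_hf]_{\bnu}$, and the terms are non-negative if $\bnu$ is non-empty. So we may replace the $\rho_m$ one at a time by the uniform measure, which gives $[f]_{\rho_1,\dots,\rho_S}\le K_1\cdots K_S\|f\|_{U^S(G)}^{2^S}$. Since $[f]_{\rho_1,\dots,\rho_S}$ and $\|f\|_{U^S(G)}$ are at most $1$, it follows that
\[
[f]_{\rho_1,\dots,\rho_S}\le[f]_{\rho_1,\dots,\rho_S}^{1/S}\le\frac{K_1+\cdots+K_S}{S}\,\|f\|_{U^S(G)}.
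\]
Taking expectations completes the proof.
\end{proof}

The Fourier sum in Lemma~\ref{lem:concat} will be bounded as follows.

\begin{lem}\label{lem:spread}
Let $K\ge1$, and let $Y$ be a random integer with $Y=O(N)$. Suppose that $\Prob(Y=0)\le KN^{-1/3}$ and that $\Prob(Y=n)\le K\tau_3(|n|)/N$ for $n\ne0$. Then
\[
\sum_{\xi\in G}\bigl|\E\,e^{2\pi\ii\xi Y/q}\bigr|^4\ll K^4(\log N)^8 .
\]
\end{lem}

\begin{proof}
Write the expectation as $\Prob(Y=0)+\phi(\xi)$, so that $|\phi|\le1$. The first term contributes $O(K^4)$. By Parseval's identity,
\[
\sum_\xi|\phi(\xi)|^4\le\sum_\xi|\phi(\xi)|^2\ll N\sum_{n\ne0}\Prob(Y=n)^2\ll K^2(\log N)^8.\qedhere
\]
\end{proof}

Finally, we need the quadratic case of Bergelson's induction scheme \cite{Bergelson}, with the resulting directions made explicit.

\begin{lem}\label{lem:PET}
For each $J\ge2$ there are $C$, $r\ge2$ and $j_1,\dots,j_r\in[J]$, depending only on $J$, such that the following holds. Let $P_1,\dots,P_J\in\Z[m]$ have degree at most $2$, and let $p_j$ be the coefficient of $m^2$ in $P_j$. For functions $f,g_1,\dots,g_J:G\to[-1,1]$ and integers $1\le K\le M$,
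\[
\Bigl|\E_{w\in G}\E_{m\in[M]}f(w)\prod_{j=1}^Jg_j(w+P_j(m))\Bigr|^C\le\E_{t_1,\dots,t_r\sim F_K}[f]_{(d_T);K}+O_J\Bigl(\frac KM\Bigr),
\]
where $T$ runs over the non-empty subsets of $[r]$ and $d_T=2\sum_{a\in T}p_{j_a}t_a$.
\end{lem}

\begin{proof}
If $|g|,|B|\le1$, then van der Corput's inequality, applied after the shift $w\mapsto w-P_*(m)$, gives
\begin{multline*}
\bigl|\E_{w,m}\,g(w+P_*(m))B(w,m)\bigr|^2\\
\le\E_{t\sim F_K}\E_{w,m}B(w,m)B\bigl(w-P_*(m+t)+P_*(m),\,m+t\bigr)+O(K/M).
\end{multline*}
So we may remove one factor, at the cost of replacing every other factor $g'(w+P(m))$ by
\[
g'(w+P(m))\;g'\bigl(w+P(m)+2(p-p_*)tm+e\bigr).
\]
Here $p$ and $p_*$ are the quadratic coefficients of $P$ and $P_*$, and $e$ does not depend on $w$ or $m$.

Give the label $j$ to the descendants of $g_j$, and the label $0$ to those of $f$. Factors with label $j$ have quadratic coefficient $p_j$, where $p_0=0$. If a factor has the same label as the one removed, its two copies merge into a single bounded function of $w+P(m)$. So each step reduces the number of factors with the removed label by one, and doubles the number with each other label.

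Remove all factors with label $1$, then all with label $2$, and so on up to label $J$. This takes $r=r(J)$ steps; let $j_a$ be the label removed at step $a$. The $2^r$th power of the original average is then at most
\[
\E_{t_1,\dots,t_r}\E_{w,m}f(w)\prod_{T\ne\emptyset}f(w-d_Tm+e_T)+O_J(K/M),
\]
with $e_T$ independent of $w$ and $m$. Replace $(w,m)$ by $(w+\sum_Td_Tl_T,\ m+\sum_Tl_T)$ and average over $l_T\in[K]$. This costs $O_J(K/M)$, and the factor indexed by $T$ does not depend on $l_T$. The lemma now follows from \eqref{eq:box} and H\"older's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bilinear}}
The substitutions $u\mapsto\ii u$ and $v\mapsto\bar v$ permute the $f_i$ transitively, up to reflection. So it suffices to treat $f=f_1$. The exponents $O(1)$ below do not depend on $C$, which is chosen at the end.

Let $\Phi(u,v)$ be the product of the four functions. The terms with $|v|\le\eps V$ contribute $O(\eps^2N^2)$, and we discard them. By Cauchy--Schwarz in $u$,
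\begin{equation}\label{eq:firstCS}
\sum_{v,v'}|\Sigma(v,v')|\gg\eps^2U^2V^4,\qquad\Sigma(v,v')=\sum_{u\in\Z[\ii]}\Phi(u,v)\Phi(u,v'),
\end{equation}
where $v$ and $v'$ are primitive with modulus in $(\eps V,V]$. The summand in $\Sigma(v,v')$ vanishes unless $|u|\le2U/\eps$. It is the product of $f(\Re uv)$ and seven bounded functions of $\Im(u\beta_i)$, where
\[
(\beta_1,\dots,\beta_7)=(v,\ \bar v,\ \ii\bar v,\ v',\ \ii v',\ \overline{v'},\ \ii\overline{v'}).
\]
The shift $u\mapsto u+\overline{\beta_i}$ fixes $\Im(u\beta_i)$ and increases $\Re uv$ by $d_i=\Re(v\overline{\beta_i})$. Write $v=v_1+\ii v_2$, $v'=v_3+\ii v_4$ and $\theta=(v_1,v_2,v_3,v_4)$. Then the $d_i=d_i(\theta)$ are the seven quadratic forms
\begin{equation}\label{eq:seven}
v_1^2\pm v_2^2,\qquad 2v_1v_2,\qquad v_1v_3\pm v_2v_4,\qquad v_2v_3\pm v_1v_4 .
\end{equation}

Put $H=\lfloor U/V\rfloor$, so that $HV^2\asymp N$. Replace $u$ by $u+\sum l_i\overline{\beta_i}$ and average over $l\in[H]^7$. The new variable satisfies $|u|\le9U/\eps$, so \eqref{eq:box} on $\Z$ and H\"older's inequality give
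\[
|\Sigma(v,v')|^{128}\ll(U/\eps)^{254}\sum_{|u|\le9U/\eps}W(\Re uv).
\]
As $v$ is primitive, $\Re uv$ takes each value $O(\eps^{-2}U/V)$ times here. Also $H|d_i|\le N$, so there is no wrap-around modulo $q$, and $\sum_{w\in\Z}W(w)=q[f]_{d_1,\dots,d_7;H}$. Hence
\[
|\Sigma(v,v')|^{128}\ll\eps^{-256}U^{256}[f]_{d_1,\dots,d_7;H}.
\]
By \eqref{eq:firstCS}, H\"older's inequality and positivity,
\begin{equation}\label{eq:avgbox}
\E_\theta[f]_{d_1(\theta),\dots,d_7(\theta);H}\gg\eps^{512},
\end{equation}
where $\theta$ is now uniform in $[-V,V]^4\cap\Z^4$. We distinguish two cases.

\smallskip
\emph{Case 1: $H\ge V$.} Here $H\gg N^{1/3}$. The event that some $d_i(\theta)$ vanishes has probability $O(1/V)$, so \eqref{eq:avgbox} remains true if we condition on its complement. For $n\ne0$ we claim that
\[
\Prob(d_i(\theta)=n)\ll\tau(|n|)/V^2 .
\]
This is clear for the first three forms in \eqref{eq:seven}. For the other four, $g=\gcd(v_1,v_2)$ must divide $n$. Given $(v_1,v_2)=g\cdot(r_1,r_2)$, there are $O(V/\max(|r_1|,|r_2|))$ choices for $(v_3,v_4)$. This gives $O(V^2)$ solutions for each $g$, which proves the claim.

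So Lemma~\ref{lem:spread} applies to $Y=d_i(\theta)h$, where $h\sim F_H$, with $K=O(1)$. Lemma~\ref{lem:concat} then gives $\|f\|_{U^S(G)}\ge\eps^{O(1)}$.

\smallskip
\emph{Case 2: $H<V$.} Here $V\gg N^{1/3}$. None of the forms \eqref{eq:seven} vanishes at $\theta_0=(2,1,1,0)$. In \eqref{eq:avgbox}, replace $\theta$ by $\theta+m\theta_0$ and average over $m\in[M]$, where $M=\lfloor\eps^{513}V\rfloor$. This costs $O(M/V)$. Expanding the box norm, we get
\[
\E_\theta\,\E_{h_1,\dots,h_7\sim F_H}\Bigl|\E_{w\in G}\E_{m\in[M]}f(w)\prod_{\be\in\{0,1\}^7\setminus\{\mathbf 0\}}f(w+P_{\be}(m))\Bigr|\gg\eps^{512},
\]
where $P_{\be}(m)=\sum_i\be_ih_id_i(\theta+m\theta_0)$. The quadratic coefficient of $P_{\be}$ is
\[
p_{\be}(h)=\sum_i\be_id_i(\theta_0)h_i .
\]
This is a non-zero linear form in $h$ which does not depend on $\theta$. It takes each value with probability at most $1/H$.

Apply Lemma~\ref{lem:PET} with $J=127$ and $K=\lfloor\eps^{C_1}V\rfloor$, where $C_1$ is a large absolute constant. We obtain
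\[
\E_h\E_{t_1,\dots,t_r\sim F_K}[f]_{(d_T);K}\ge\eps^{O(1)},\qquad d_T=2\sum_{a\in T}p_{\be(a)}(h)\,t_a,
\]
for certain fixed non-zero vectors $\be(1),\dots,\be(r)$. Since $H\gg\eps^{-C}$, we may condition $h$ on the event that no $p_{\be}(h)$ vanishes.

Let $\nu_T$ be the direction attached to $d_T$, and fix $a_0\in T$. Since $0\le\widehat{F_K}\le1$,
\[
\E_{h,t}\,\widehat{\nu_T}(\xi)=\E_h\E_{l\sim F_K}\prod_{a\in T}\widehat{F_K}\bigl(2\xi l\,p_{\be(a)}(h)\bigr)\le\E\,e^{2\pi\ii\xi Y/q},
\qquad Y=2\,p_{\be(a_0)}(h)\,l\,t_{a_0}.
\]
We have $Y=O(N)$ and $\Prob(Y=0)\le2/K$. For $n\ne0$ we have $\Prob(Y=n)\ll\tau_3(|n|)/(HK^2)$. So the hypotheses of Lemma~\ref{lem:spread} hold with parameter $\eps^{-O(1)}$. Lemma~\ref{lem:concat}, with the random variable $(h,t)$, again gives $\|f\|_{U^S(G)}\ge\eps^{O(1)}$.

\smallskip
The Gowers norms increase with their order, so we may take $s$ to be the larger of the two values of $S$. Choosing $C$ large completes the proof.\qed

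\section{Proof of Proposition \ref{prop:pairs}}\label{sec:pairs}
Put $t=2^{\kappa-2}$ and
\[
\mathcal E=x\LL^{2t-1-\min(1,\,t/2)}.
\]

\subsection{Factorisation}
Let $\G$ be the set of primitive Gaussian integers of odd norm. Each $m\in\mathcal M$ is the norm of exactly $4\cdot2^{\omega(m)}$ elements of $\G$, and no other norms occur. We consider pairs $(u,v)\in\G^2$ with coprime norms, and we write
\[
n=2|uv|^2,\qquad z_1=(1+\ii)uv,\qquad z_2=(1+\ii)u\bar v .
\]
We always assume that $n\le x$. Interchanging $u$ and $v$ fixes $z_1$ and replaces $z_2$ by $\ii\overline{z_2}$.

A primitive ideal of norm $n\in\A$ is determined by choosing one of two conjugate prime ideals above each odd prime factor of $n$. There are $2^{\omega(n)-1}$ such ideals, and $P=1$ on exactly $2R(n)$ of them. Each ordered pair of these ideals equals $((z_1),(z_2))$ for exactly $16$ pairs $(u,v)$: the factor $u$ collects the primes at which the two choices agree. The two ideals are equal or conjugate exactly when $u$ or $v$ is a unit.

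When $j=2$ we exclude the pairs in which $u$ or $v$ is a unit. With this convention,
\begin{equation}\label{eq:count}
\sum_{2|uv|^2=n}\ \prod_{i\le j}P(z_i)=4^{j+1}2^{(2-j)\omega(n)}(R(n))_j\qquad(j=0,1,2).
\end{equation}
So the sum in Proposition~\ref{prop:pairs} equals $\frac14\LL^{-2\kappa}\mathcal T$, where
\[
\mathcal T=\sum_{u,v}t^{\omega(n)}\Sg(n)^{b-j}\prod_{i\le j}\frac{\LL^2}4P(z_i).
\]
We have to show that
\begin{equation}\label{eq:target}
\mathcal T-4c(\kappa,b)\,x\LL^{2t-1}\lessapprox\mathcal E .
\end{equation}

\subsection{The Exceptional Pairs}
Call $(u,v)$ \emph{good} if
\[
P^+(|u|^2)>y,\qquad P^+(|v|^2)>y,\qquad\bigl|\log|u/v|\bigr|>L^2,
\]
and \emph{bad} otherwise. We claim that
\begin{equation}\label{eq:bad}
\sum_{(u,v)\ \mathrm{bad}}t^{\omega(n)}\prod_{i\le j}\LL^2P(z_i)\lessapprox\mathcal E\qquad(j=0,1,2).
\end{equation}
We may assume that $n\in\A^*$ and, by symmetry, that $u=u_0\varpi$ with $|\varpi|^2=P^+(n)$. Then $v$ belongs to the set $\mathcal V$ of elements of $\G$ such that
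\[
P^+(|v|^2)\le y\qquad\text{or}\qquad\sqrt x\,e^{-2L^2}\le|v|^2\le\sqrt x\,e^{L^2}.
\]
The numbers $\beta_1=(1+\ii)u_0v$ and $\beta_2=(1+\ii)u_0\bar v$ are primitive, and they are non-associate when $j=2$. Summing over $\varpi$ by Lemma~\ref{lem:sieve}, and then using \eqref{eq:mertens}, we find that the sum in \eqref{eq:bad} is
\[
\lessapprox\frac x\LL\sum_{\substack{u_0\in\G\\|u_0|^2\le x}}\frac{t^{\omega(|u_0|^2)}}{|u_0|^2}\sum_{v\in\mathcal V}\frac{t^{\omega(|v|^2)}}{|v|^2}
\ll\frac x\LL\,\LL^t\bigl(\LL^{t/2}+L^2\LL^{t-1}\bigr).
\]
This proves \eqref{eq:bad}.

\subsection{Passing to the Cram\'er Model}
For an even function $g$ on $\Z$, put
\[
\mathcal T(g)=\sum_{(u,v)\ \mathrm{good}}t^{\omega(n)}\Sg(n)^{b-j}\prod_{i\le j}g(\Re z_i)g(\Im z_i).
\]
Only a negligible number of $n\le x$ have a representation $r^2+s^2$ in which $|r|$ is a proper prime power or $|r|\le\sqrt xe^{-L^2}$. For the other $n$ we have
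\[
\Lambda(\Re z_i)\Lambda(\Im z_i)=\tfrac14\LL^2P(z_i)\bigl(1+O(L^2/\LL)\bigr).
\]
All terms are non-negative, so \eqref{eq:Sbounds} and \eqref{eq:bad} give
\begin{equation}\label{eq:toLambda}
\mathcal T-\mathcal T(\Lambda)\lessapprox\mathcal E+\mathcal T(\Lambda)/\LL .
\end{equation}

Take $N=\lceil2\sqrt x\rceil$, and define $Q$ and $\Lambda_Q$ by \eqref{eq:cramer}.

\begin{lem}\label{lem:transfer}
The difference $\mathcal T(\Lambda)-\mathcal T(\Lambda_Q)$ is negligible.
\end{lem}

\begin{proof}
By symmetry we may restrict to $|u|>e^{L^2}|v|$. By telescoping, the difference is at most $\LL^4$ times the sum of the absolute values of $2j$ expressions
\[
\sum_{u,v}t^{\omega(n)}\Sg(n)^{b-j}f_1(\Re z_1)f_2(\Im z_1)f_3(\Re z_2)f_4(\Im z_2).
\]
Here the $f_i$ are bounded by $1$ and supported on $[-N,N]$, and one of them is $\LL^{-1}(\Lambda-\Lambda_Q)\mathbf 1_{[-N,N]}$. We separate $u$ from $v$ in four steps. Let $B$ be a large constant.

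(i) For odd $\ell$, the factor $\sigma_\ell(n)^{b-j}$ is a quadratic polynomial in $(\frac n\ell)$, and the absolute values of its coefficients have sum $1+O(1/\ell)$. Hence $\Sg(n)^{b-j}$ is a linear combination of completely multiplicative functions of $n$ bounded by $1$, with coefficients of total size $\lessapprox1$.

(ii) Write $t^{\omega(n)}=t\cdot t^{\omega(|u|^2)}t^{\omega(|v|^2)}$, and detect the coprimality of the norms by $\sum\mu(d)$, where $d$ divides both $|u|^2$ and $|v|^2$. Discard the terms with $d>\LL^B$. These have $d^2\mid n$, so they involve only $O(x\LL^{-B})$ values of $n$.

(iii) Discard the terms in which $t^{\omega(|u|^2)}$ or $t^{\omega(|v|^2)}$ exceeds $\LL^B$. These have $\tau(n)^{\kappa}>\LL^B$, so they involve only $x\LL^{O(1)-B}$ values of $n$.

(iv) Split the ranges of $|u|$ and $|v|$ into intervals of the form $(Y,(1+\LL^{-B})Y]$. Retain only the boxes which lie entirely in the region $2|uv|^2\le x$, $|u|>e^{L^2}|v|$. For each $v$, a discarded $u$ lies in one of two annuli of relative width $O(\LL^{-B})$ and of radius $\gg y^{1/2}$ and $\ll\sqrt x/|v|$. So we lose $O(x\LL^{1-B})$ pairs.

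By \eqref{eq:CS}, the discarded terms contribute $x\LL^{O(1)-B/2}$, where the $O(1)$ does not depend on $B$. What remains is a linear combination, with coefficients of total size $\LL^{O(B)}$, of sums of the type in Proposition~\ref{prop:bilinear}, with $(1+\ii)u$ in the role of $u$. For a given box we take $V$ to be the upper end of the range of $|v|$, and $U=N/V$. Then $|(1+\ii)u|\le U$, $V\ge y^{1/2}$ and $U/V\ge e^{L^2}$. By Proposition~\ref{prop:bilinear} with $\eps=\LL^{-A}$ and Theorem~\ref{thm:Leng}, each of these sums is negligible. Since $B$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The Main Term}
For odd $\ell$ and real $a\ge0$, let
\[
\gamma_\ell(a)=\E_{r\in(\Z/\ell\Z)^\times}\sigma_\ell(r)^a=\Bigl(1-\frac1\ell\Bigr)^{-2a}\left\{\frac12+\frac12\Bigl(1-\frac4{\ell-\chi(\ell)}\Bigr)^a\right\}=1+O_a(\ell^{-2}).
\]
For even $n\le x$, put
\[
G_b(n)=\prod_{\ell\mid n}\Bigl(1-\frac1\ell\Bigr)^{-2b}\prod_{\ell\nmid n}\gamma_\ell(b)\lessapprox1 .
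\]

To evaluate $\mathcal T(\Lambda_Q)$, write $u=u_0\varpi$ and $v=v_0\varpi'$, where $|\varpi|^2=P^+(|u|^2)$ and $|\varpi'|^2=P^+(|v|^2)$. Put $n_0=2|u_0v_0|^2$. Consider all quadruples $(u_0,v_0,\varpi,\varpi')$ in which $u_0,v_0\in\G$ have coprime norms and
\begin{equation}\label{eq:quad}
\begin{gathered}
|\varpi|^2>\max\{y,P^+(|u_0|^2)\},\qquad|\varpi'|^2>\max\{y,P^+(|v_0|^2)\},\\
n_0|\varpi\varpi'|^2\le x,\qquad\bigl|\log|u_0\varpi/(v_0\varpi')|\bigr|>L^2 .
\end{gathered}
\end{equation}
If $n$ is not divisible by the square of a prime exceeding $y$, these quadruples correspond $16$-to-$1$ to the good pairs. The other $n$ form a set of negligible size. So, up to a negligible error,
\[
\mathcal T(\Lambda_Q)=\frac1{16}\sum_{u_0,v_0,\varpi,\varpi'}t^{\omega(n_0)+2}\prod_{\ell\le Q}\Phi_\ell(\varpi,\varpi'),
\]
where
\[
\Phi_\ell(\varpi,\varpi')=\sigma_\ell(n)^{b_\ell-j}\prod_{i\le j}\Bigl(1-\frac1\ell\Bigr)^{-2}\mathbf 1_{\ell\nmid\Re z_i\Im z_i}.
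\]
Here $b_\ell=b$ for $\ell\le\LL^2$, and $b_\ell=j$ otherwise. For fixed $u_0$ and $v_0$, we regard $\Phi_\ell$ as a function on pairs of elements of $(\Z[\ii]/\ell)^\times$.

If $\ell\mid n_0$, then $\ell$ divides the norm of $z_i$ but not $z_i$ itself. So $\ell\nmid\Re z_i\Im z_i$, and $\Phi_\ell$ is the constant $(1-1/\ell)^{-2b_\ell}$.

If $\ell\nmid n_0$, then $0\le\Phi_\ell\le1+O(1/\ell)$, and for each $\varpi'$ the mean over $\varpi$ is $1+O(1/\ell)$. Now let $\varpi$ and $\varpi'$ be independent and uniform in $(\Z[\ii]/\ell)^\times$. Then $z_1$ is uniform and independent of $\varpi'$. Also $\overline{\varpi'}/\varpi'$, and hence $z_2/z_1$, is uniform in the subgroup of elements of norm $1$. So $n$ is uniform in $(\Z/\ell\Z)^\times$, and, given $n$, the points $z_1$ and $z_2$ are independent and uniform on the circle of norm $n$. By the count preceding \eqref{eq:sigma}, the mean of $\Phi_\ell$ is $\gamma_\ell(b_\ell)$.

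When the other three variables are fixed, \eqref{eq:quad} confines $|\varpi|^2$ to at most two intervals, and likewise for $|\varpi'|^2$. Apply Lemma~\ref{lem:equi} to the sum over $\varpi$, and then apply it to the sum over $\varpi'$ with the functions $\E_\varpi\Phi_\ell$. Each application costs
\[
\ll_A\LL^{-A}\sum_{u_0,v_0}\ \sum_{|\varpi|^2\le x}\frac{t^{\omega(n_0)}x}{n_0|\varpi|^2}\ll x\LL^{O(1)-A},
\]
which is negligible. Thus we may replace every $\Phi_\ell$ by its mean. The product of the means is $G_b(n)(1+O(1/\LL))$, because
\[
\sum_{\ell\mid n,\ \ell>\LL^2}\frac1\ell+\sum_{\ell>\LL^2}\frac1{\ell^2}\ll\frac1\LL .
\]
We now return to good pairs, restore the bad pairs by the case $j=0$ of \eqref{eq:bad}, and use the case $j=0$ of \eqref{eq:count}. This gives
\begin{equation}\label{eq:TQ}
\mathcal T(\Lambda_Q)=4\bigl(1+O(1/\LL)\bigr)\sum_{n\in\A}2^{\kappa\omega(n)}G_b(n)+O(L^{O(1)}\mathcal E).
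\end{equation}

Put $\alpha=2^{\kappa-1}=2t$. The Dirichlet series of $m\mapsto\mathbf 1_{\mathcal M}(m)2^{\kappa\omega(2m)}G_b(2m)$ is
\[
2^{\kappa+2b}\prod_{\ell>2}\Bigl(\gamma_\ell(b)+\Bigl(1-\frac1\ell\Bigr)^{-2b}\frac{\alpha(1+\chi(\ell))}{\ell^s-1}\Bigr).
\]
This equals $(\zeta(s)L(s,\chi))^\alpha$ times an Euler product which converges absolutely for $\Re s>1/2$. We apply the Selberg--Delange theorem \cite[Chapter II.5]{Tenenbaum} to the sum over $m\le x/2$. Since $L(1,\chi)=\pi/4$, the sum in \eqref{eq:TQ} is $c(\kappa,b)x\LL^{2t-1}(1+O(1/\LL))$, where
\[
c(\kappa,b)=\frac{2^{\kappa+2b-1}}{\Gamma(\alpha)}\Bigl(\frac\pi8\Bigr)^\alpha\prod_{\ell>2}\Bigl(1-\frac1\ell\Bigr)^{\alpha}\Bigl(1-\frac{\chi(\ell)}\ell\Bigr)^\alpha\Bigl(\gamma_\ell(b)+\Bigl(1-\frac1\ell\Bigr)^{-2b}\frac{\alpha(1+\chi(\ell))}{\ell-1}\Bigr).
\]
For $\kappa=b=k$ this is \eqref{eq:ck}. Together with \eqref{eq:toLambda} and Lemma~\ref{lem:transfer}, this proves \eqref{eq:target}, and hence Proposition~\ref{prop:pairs}.\qed

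\section{Proof of Theorems \ref{thm:main} and \ref{thm:all}}\label{sec:main}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:all}, because $E^*(k)=E(k)-1\ge-2$ for $k\ge4$. To prove Theorem~\ref{thm:all}, define, for integers $R\ge0$,
\[
\psi_k(R)=R^k\mathbf 1_{R\ge1}-R-(2^{k-1}-1)(R)_2 .
\]
This vanishes at $R=0,1,2$, and
\begin{equation}\label{eq:decomp}
\sum_{\substack{n\le x\\R(n)>0}}R(n)^k=\mathcal S_1(x)+(2^{k-1}-1)\mathcal S_2(x)+\sum_{n\in\A}\psi_k(R(n)).
\end{equation}

By the prime number theorem, applied in each variable,
\[
2\mathcal S_1(x)=\iint_{\substack{r,s\ge2\\r^2+s^2\le x}}\frac{dr\,ds}{\log r\log s}+O\Bigl(\frac x{\LL^4}\Bigr).
\]
Rescale by $\sqrt x$ and expand the logarithms. The integral of $\log(rs)$ over the positive quarter of the unit disc is $-\frac\pi4(1+\log4)$, so
\begin{equation}\label{eq:S1}
\mathcal S_1(x)=\frac\pi2\frac x{\LL^2}+\pi(1+\log4)\frac x{\LL^3}+O\Bigl(\frac x{\LL^4}\Bigr).
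\end{equation}
Proposition~\ref{prop:pairs} with $\kappa=b=j=2$ gives
\begin{equation}\label{eq:S2}
\mathcal S_2(x)-c_2x\LL^{-3}\lessapprox x\LL^{-7/2}.
\end{equation}
We have $E^*(k)\ge E(k_*)>-7/2$. In view of \eqref{eq:rR}, it therefore remains to prove that
\begin{equation}\label{eq:psi}
\sum_{n\in\A}\psi_k(R(n))-\mathbf 1_{k>k_*}c_kx\LL^{E(k)}\lessapprox x\LL^{E^*(k)}.
\end{equation}

\subsection{The Range $k\le k_*$}
Here $\psi_k(R)\ll R^{k_*}\mathbf 1_{R\ge3}$. Since $2<k_*<3$, by considering the cases $R\le\eta$ and $R>\eta$ we find that
\[
R^{k_*}\mathbf 1_{R\ge3}\ll\eta^{k_*-2}(R)_2+\eta^{k_*-3}(R)_3 .
\]
Proposition~\ref{prop:upper} now gives
\begin{equation}\label{eq:three}
\sum_{\substack{n\le x\\R(n)\ge3}}R(n)^{k_*}\lessapprox x\LL^{E(k_*)},
\end{equation}
and \eqref{eq:psi} follows.

\subsection{The Range $k>k_*$}
Put $\kappa=\max\{k,k_*+1\}$. By Proposition~\ref{prop:pairs}, with both parameters equal to $k$ and with $j=0$ and $j=1$,
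\[
\sum_{n\in\A}\bigl(\lambda^k+k\lambda^{k-1}(R-\lambda)\bigr)-c_kx\LL^{E(k)}\lessapprox x\LL^{E(k)-\min(1,\,2^{k-3})}.
\]
The last exponent is at most $E(\kappa)-1$ if $k\ge3$, and at most $-7/2$ if $k_*<k<3$. So it suffices to show that
\[
\sum_{n\in\A^*}|D(n)|\lessapprox x\LL^{E^*(k)},\qquad D(n)=\psi_k(R)-\lambda^k-k\lambda^{k-1}(R-\lambda).
\]

Suppose first that $\eta(n)<1$, and put $j=\lceil k\rceil\ge3$. We have $\psi_k(R)\ll(R)_3+(R)_j$. Using \eqref{eq:Sbounds}, we get
\[
D(n)\lessapprox\eta^{k_*}+\eta^{k_*-1}R+\eta^{k_*-3}(R)_3+\eta^{k_*-j}(R)_j .
\]
By Proposition~\ref{prop:upper}, these $n$ contribute $\lessapprox x\LL^{E(k_*)}$.

Now suppose that $\eta(n)\ge1$. By Taylor's theorem,
\[
D(n)\ll\eta^{k_*-1}R+\eta^{k_*-2}(R)_2+(R+\lambda)^{k-2}(R-\lambda)^2 .
\]
The first two terms again contribute $\lessapprox x\LL^{E(k_*)}$. For the third, let $C=C(k)$ be as in Proposition~\ref{prop:upper}, and put $T=L^{C+3}$.

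If $R\le T\eta$, the third term is $\lessapprox\eta^{\kappa-2}(R-\lambda)^2$. By Corollary~\ref{cor:variance}, its sum is $\lessapprox x\LL^{E^*(k)}$.

If $R>T\eta$, put $J=\lfloor L\rfloor$. Then $R\ge\lambda$ and $R\ge2J$, so the third term is
\[
\ll R^k\le(T\eta)^{k-J}R^J\le2^JT^{k-J}\eta^{k-J}(R)_J .
\]
By Proposition~\ref{prop:upper}, its sum is $\lessapprox(2/L^3)^Jx\LL^{E(k)}$, which is negligible. This proves \eqref{eq:psi} and Theorem~\ref{thm:all}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:factorial}]
The formula for the third moment is the case $k=3$ of Theorem~\ref{thm:all}. For $k=1,2$, the formula for $\mathcal S_k$ follows from \eqref{eq:S1} and \eqref{eq:S2}. For $k=3$ it follows from \eqref{eq:psi}, because $\psi_3(R)=(R)_3$. For $k\ge4$, use $(R)_k=R^k+O(R^{k-1})$, together with \eqref{eq:rR} and Theorem~\ref{thm:all}.
\end{proof}

\section{Integers with Several Representations}\label{sec:mass}
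We now prove Theorem~\ref{thm:mass}. The difference $\mathcal S_2(x)-2\mathcal N_2(x)$ and the number of $n\le x$ with $R(n)\ge3$ are both bounded by the sum in \eqref{eq:three}. With \eqref{eq:S2}, this gives the formula for $\mathcal N_2(x)$ and the upper bound.

For the lower bound, let $B\ge3$ be an absolute constant to be chosen. Choose the integer $K$ so that $\eta_0=2^K/\LL^2$ lies in $[L^B,2L^B)$, and let
\[
\mathcal B=\{n\in\A:\omega(n)=K,\ \Sg(n)\ne0\}.
\]
Put $K_*=2^{k_*-1}L=2L/\log2$. Then $K=K_*+O_B(\log L)\le3L$.

The set $\mathcal B$ contains every $n=2mp\le x$ of the following form: $m$ is a product of $K-2$ distinct primes congruent to $1$ modulo $4$ from $(L^2,x^{1/L^2}]$, while $p>\sqrt x$, $p\equiv1\pmod4$ and $2mp\equiv2\pmod{15}$. For each $m$ there are $\gg x/(m\LL)$ such primes $p$. The reciprocals of the primes allowed in $m$ have sum $\Sigma=L/2+O(\log L)$, and any $K$ of them have sum at most $1$. Hence
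\[
\#\mathcal B\gg\frac x\LL\frac{(\Sigma-1)^{K-2}}{(K-2)!}\ge L^{-O(1)}\frac x\LL\,2^{-k_*K}\frac{K_*^K}{K!}.
\]
By Stirling's formula, $K_*^K/K!\gg e^{K_*}/\sqrt L$. It follows that
\[
\#\mathcal B\ge L^{-C_1}\eta_0^{-k_*}x\LL^{E(k_*)},
\]
with $C_1\ge0$ independent of $B$.

If $n\in\mathcal B$ and $R(n)<r$, then \eqref{eq:Sbounds} gives $(R(n)-\lambda(n))^2\gg\eta_0^2L^{-4}$ for large $x$. By Corollary~\ref{cor:variance} with $\kappa=k_*+1$, the number of such $n$ is at most
\[
L^{C_2}\eta_0^{-k_*-1}x\LL^{E(k_*)},
\]
with $C_2\ge0$ independent of $B$. Take $B=C_1+C_2+3$. Then at least half of the elements of $\mathcal B$ have $R(n)\ge r$. Since $E(k_*)=-3-2\delta$, this proves the lower bound.\qed

\begin{rem}
For $R\ge3$ we have $\psi_0(R)=\binom{R-1}2\ge1$. Thus \eqref{eq:decomp}--\eqref{eq:S2} and Theorem~\ref{thm:mass} show that the error term in Theorem~\ref{thm:all} is sharp at $k=0$, up to the power of $\log\log x$. Explicitly,
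\[
\#\{n\le x:r_2(n)>0\}=\frac\pi2\frac x{(\log x)^2}+\Bigl(\pi(1+\log4)-\frac{c_2}2\Bigr)\frac x{(\log x)^3}+\frac{x(\log\log x)^{O(1)}}{(\log x)^{3+2\delta}}.
\]
\end{rem}

\end{document}
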